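\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathrsfs,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
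\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathscr D}
\newcommand{\one}{\mathbf 1}
\newcommand{\GS}{\mathrm{GS}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}

\title{Intrinsic mirrors and Hodge diamonds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a maximal Kulikov degeneration of projective Calabi--Yau $n$-folds $X$
we prove that every smooth fiber $Y$ of the Gross--Siebert intrinsic mirror
family has the rotated Hodge diamond, $h^{n-p,q}(Y)=h^{p,q}(X)$. The
dimension is arbitrary, and no toric structure or Lagrangian fibration is
assumed. We also show that a smooth fiber can exist only if the limit mixed
Hodge structure of the degeneration is Hodge--Tate. The proof identifies the
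quantum cohomology of a root stack of the degeneration, away from a vertex,
with the functions on the conormal bundle of the cone over a mirror.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry takes its name from an observation about Hodge numbers:
Calabi--Yau $n$-folds tend to come in pairs $X,Y$ with
$h^{p,q}(X)=h^{n-p,q}(Y)$. The equality has been proved for pairs built from
dual combinatorial data. The intrinsic construction of Gross and Siebert
\cite{GS} needs no such data. It starts from a maximal degeneration of $X$
and writes down the homogeneous coordinate ring of a candidate mirror by
counting rational curves. Nothing in this ring refers to differential forms,
and it has remained open whether the construction passes the test that gave
the subject its name. We prove that it does, for Kulikov degenerations in
every dimension, whenever the mirror is smooth.

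Our starting point is the work of Budur \cite{Budur} on affine log
Calabi--Yau varieties. When the mirror is smooth, he recovers both the
Gross--Siebert algebra and its polyvector fields from the homology of a
formal-loop space \cite[Theorems~1.8 and~1.9]{Budur}, and he lists the
relative mirror construction among the problems left open. His loop complex
requires an affine target. For a degeneration of compact varieties we replace
it by a Koszul complex on the quantum cohomology of a root stack.

\subsection{The Hodge diamond of the intrinsic mirror}
Let $C$ be a smooth affine complex curve with a point $0$, which we may take
to be a principal divisor. A \emph{maximal Kulikov degeneration} is a flat
projective morphism $\pi:\cX\to C$ with connected fibers of dimension
$n\ge1$, smooth over $C\setminus0$, such that $\cX$ is smooth, $K_\cX\sim0$,
and $D=\pi^{-1}(0)=\sum_iD_i$ is a reduced simple-normal-crossings divisor
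with a zero-dimensional stratum. We also require every nonempty intersection
$D_I=\bigcap_{i\in I}D_i$ to be connected; this can always be arranged by a
base change and a toroidal modification. Write $X$ for a smooth fiber. Its
canonical bundle is trivial, and we impose no other condition on it.

Choose a finitely generated saturated monoid $Q$ of numerical classes of
vertical curves which contains the effective classes and has no nontrivial
units. Gross and Siebert construct a flat projective family
\[
 \check\cX=\Proj R^\GS\longrightarrow\Spec\C[[Q]],
\]
the \emph{intrinsic mirror family}. We recall it in Section~\ref{sec:gs}.

\begin{theorem}[Mirror symmetry for Hodge numbers]\label{thm:main}
Let $\cX\to C$ be a maximal Kulikov degeneration, and let $Y$ be a smooth
geometric fiber of its intrinsic mirror family.
\begin{enumerate}[(i)]
\item The variety $Y$ is connected of dimension $n$, its canonical bundle is
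trivial, and
\[
 h^{n-p,q}(Y)=h^{p,q}(X)\qquad\text{for all }p,q.
\]
\item One has $H^{p,q}(D_I)=0$ for $p\ne q$ and $I\ne\varnothing$. In
particular, the limit mixed Hodge structure on $H^*(X)$ is Hodge--Tate.
\end{enumerate}
\end{theorem}

Thus $\chi(Y)=(-1)^n\chi(X)$ and $\dim H^1(Y,T_Y)=h^{1,1}(X)$. For
threefolds, $h^{1,1}$ and $h^{2,1}$ are exchanged. Part (ii) can also be read
without any hypothesis on the mirror: if some stratum has a class of type
$(p,q)$ with $p\ne q$, then every fiber of the mirror family is singular.

\subsection{Quantum cohomology as a conormal bundle}
A \emph{model} is a variety obtained from $\cX$ by a sequence of blowups of
strata, possibly empty. Write its central fiber as $\sum_{i=1}^rm_iD_i$. For
a suitable integer $\ell$, let $\cM$ be the stack obtained by taking a root
of order $\ell/m_i$ of each $D_i$. Its first Chern class vanishes rationally.
Let $t_i$ be the unit of the first twisted sector along $D_i$, and let $A$ be
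the quantum cohomology ring of $\cM$ at the point $\sum_ix_it_i$. It is a
finite free algebra over $\C[[s]][x_1,\ldots,x_r]$, where $s$ records the
degree of curves. Put $\K=\C(\!(s)\!)$.

\begin{theorem}[The conormal description]\label{thm:conormal}
The ring $A$ has a bigrading $A=\bigoplus A^k_m$, with
$k\in\frac12\N$ and $m\in\Z$, satisfying the following.
\begin{enumerate}[(i)]
\item The subring $R=A^0$ is generated by the $t_i$. It is a flat graded
deformation over $\C[[s]]$ of the Stanley--Reisner ring of the dual complex.
\item Suppose that $R_\K$ is generated in degree one and that
$Y_\ell=\Proj R_\K$ is smooth. Let $U\subset\A^r_\K\setminus0$ be the
punctured cone over $Y_\ell$, embedded by the $t_i$. Then the sheaf of
algebras defined by $A$ on $U$ is the symmetric algebra of the normal bundle
of $U$.
\end{enumerate}
\end{theorem}

We call $Y_\ell$ an \emph{orbifold mirror}. The quantum connection in the
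directions $x_i$ deforms $A$ to a module over a Weyl algebra, and the second
grading comes from an Euler operator in that algebra. Each equation of $U$
then acts on $A$ by a derivation. These derivations embed the conormal bundle
of $U$ in the spectrum of $A$. Poincar\'e duality shows that any further
part of the spectrum would meet the conormal bundle over a divisor in
$|-2K_{Y_\ell}|$, and the Hilbert polynomial leaves no room for such a
divisor.

The derived restriction of the conormal bundle to the zero section is the
algebra of polyvector fields on $U$. On the other hand, the same Koszul
complex at $s=0$ computes the weight-graded cohomology of a punctured
neighborhood of $D$. The fundamental solution of the quantum connection shows
that no cohomology is lost between $s=0$ and the generic point. This proves
Theorem~\ref{thm:main} for orbifold mirrors.

\subsection{Comparison with the Gross--Siebert family}
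Orbifold and logarithmic structure constants differ in general
\cite{JohnstonRoot}. Any finite number of them agree on a suitable model,
and we show that this is enough.

\begin{theorem}[Approximation by orbifold mirrors]\label{thm:approx}
Let $Y$ be a smooth geometric fiber of the intrinsic mirror family. There are
a model, a polarization, and an integer $\ell$ such that $R_\K$ is generated
in degree one and $Y_\ell$ is smooth with the same Hodge numbers as $Y$.
\end{theorem}

\subsection{Earlier work}
Batyrev and Borisov \cite{BB} proved the duality of stringy Hodge numbers for
complete intersections in toric varieties. Gross and Siebert \cite{GSII}
proved the duality for toric degenerations, under simplicity hypotheses on
the singularities of the associated affine manifold. Ganatra, Perutz, and
Sheridan \cite{GPS} deduce Hodge-theoretic mirror symmetry from homological
mirror symmetry. For intrinsic mirrors of compact varieties, Goncharov
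\cite{Goncharov} recovers the toric degeneration mirror of K3 surfaces. Bai
and Haney \cite{BH} embed the perfect complexes on a Floer-theoretic version
of the mirror in a Fukaya category, for certain toric degenerations.

Several ideas below come from elsewhere. Mirror algebras defined by root
stacks are due to Tseng and You \cite{TY}, and their comparison with
logarithmic invariants to Battistella, Nabijou, and Ranganathan \cite{BNR}
and Johnston \cite{JohnstonRoot}. The plan of Section~\ref{sec:conormal},
which defines a map by iterated derivations and computes its generic rank at
a maximal face, follows the proof of \cite[Theorem~1.8]{Budur}, although no
result of that paper is used. The use of Calabi--Yau duality to exclude extra
components is modeled on automatic generation for Fukaya categories
\cite{PerutzSheridan,Pomerleano}. The Lagrangian nature of the spectrum of
quantum cohomology goes back to Givental and Kim \cite{GK}, and the
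description of a quantum module as a Fourier transform is familiar for toric
varieties \cite{RS}.

\subsection{What remains open}
Smoothness is a hypothesis, as it is in \cite{Budur}, and we give no
sufficient condition for it. It can fail, as Example~\ref{ex:quintic} shows.
We do not treat degenerations without a smooth minimal model. Finally,
Theorem~\ref{thm:main} compares dimensions; the approximation argument gives
no canonical isomorphism.

\subsection{Organization}
Part~\ref{part:one} concerns root stacks. Section~\ref{sec:module} defines
the quantum module, Section~\ref{sec:zero} computes it at $s=0$, and
Section~\ref{sec:grading} constructs the bigrading. Part~\ref{part:two}
concerns mirrors. Section~\ref{sec:conormal} completes the proof of
Theorem~\ref{thm:conormal}, Section~\ref{sec:hodge} computes the Hodge
numbers of orbifold mirrors, and Section~\ref{sec:gs} proves
Theorems~\ref{thm:approx} and~\ref{thm:main}. Part~\ref{part:three} contains
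two examples. Cohomology has complex coefficients throughout.

\part{The quantum module of a root stack}\label{part:one}

\section{Root stacks and their quantum modules}\label{sec:module}

This section fixes notation and records two consequences of the flatness of
the quantum connection. Until Section~\ref{sec:gs} we fix one model and
denote it again by $\cX$.

\subsection{The dual complex}
Write $\pi^*(0)=\sum_{i=1}^rm_iD_i$, $D=\sum_iD_i$, and $D_\varnothing=\cX$.
Blowing up strata preserves connectedness of the $D_I$ and the relations
\begin{equation}\label{eq:cy}
 K_\cX+D\sim0,\qquad \textstyle\sum_im_iD_i\sim0.
\end{equation}
Let $e_i$ be the standard basis of $\Z^r$ and $e_I=\sum_{i\in I}e_i$. For
$v\in\Z^r$ put $I(v)=\{i:v_i>0\}$, and call $|v|=\sum_im_iv_i$ the
\emph{height} of $v$. The integral points of the cone over the dual complex
form the set
\[
 B(\Z)=\{v\in\N^r:D_{I(v)}\ne\varnothing\}.
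\]
A blowup of a stratum subdivides this cone complex, so $B(\Z)$ and its height
function do not depend on the model. The monomials $t^v$ with $v\in B(\Z)$
are a basis of the Stanley--Reisner ring
$\C[t_1,\ldots,t_r]/(t_I:D_I=\varnothing)$, where $t_I=\prod_{i\in I}t_i$.

\begin{lemma}\label{lem:hilbert}
Every minimal stratum is a point. For $m\ge1$, the number $h(m)$ of points of
$B(\Z)$ of height $m$ is a polynomial of degree $n$. If a smooth polarized
variety $(Y,L)$ of pure dimension $n$ has Hilbert polynomial $h$, then
$K_Y\cdot L^{n-1}=0$.
\end{lemma}
\begin{proof}
We may work on the Kulikov degeneration. Its minimal strata are birational to
one another \cite[Theorem~4.40]{Kollar}, hence are points. By adjunction,
each one-dimensional stratum then contains exactly two of them. If $f_j$ is
the number of $j$-simplices of the dual complex, this gives
$2f_{n-1}=(n+1)f_n$. Therefore the coefficient of $m^{n-1}$ in
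$h(m)=\sum_jf_j\binom{m-1}{j}$ vanishes. Now apply Riemann--Roch.
\end{proof}

\subsection{The root stack}
Fix an even integer $\ell$ such that every $\ell_i=\ell/m_i$ is an integer
at least $3$. Let $\cM\to\cX$ be the root stack of order $\ell_i$ along
$D_i$, with divisors $\mathcal D_i$ satisfying $\ell_i\mathcal D_i=D_i$. By
\eqref{eq:cy}, its canonical class $K_\cX+D-\ell^{-1}\sum_im_iD_i$ is
rationally trivial. Its Chen--Ruan cohomology is
\[
 H=\bigoplus_{0\le v_i<\ell_i}H^*(D_{I(v)})\,\one_v,
\]
where the sector $\one_v$ has age $\sum_iv_i/\ell_i=|v|/\ell$. We multiply
the complex Chen--Ruan degree by $\ell$. Thus
\[
 \deg(\alpha\one_v)=\tfrac12\ell j+|v|\quad\text{for }\alpha\in H^j,
 \qquad\deg x_i=\ell-m_i,\qquad\deg u=\ell,\qquad\deg s=0,
\]
where $x_1,\ldots,x_r,u,s$ are variables. Put $\oo=\C[[s]]$.

Since $C$ is affine, the moduli stacks of twisted stable maps to $\cM$ are
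proper over $C$, and their evaluation maps are proper. The genus-zero theory
of \cite{AGV} therefore applies; see \cite[Section~4]{Shoemaker} for
non-proper targets. We use its standard properties. The big quantum product
on $H$ is associative and supercommutative, it satisfies the degree and
divisor axioms, and its Dubrovin connection is flat. The compactly supported
Chen--Ruan cohomology $H_c$ is a module for this product, dual to $H$ under
the Poincar\'e pairing.

\subsection{The quantum module}
Fix a relatively ample class $\omega$ on $\cX$, and count a curve class
$\beta$ with weight $s^{\omega\cdot\beta}$. Let $*$ be the quantum product at
$\tau=\sum_ix_i\one_{e_i}$. It is homogeneous and the $x_i$ have positive
degree, so it depends polynomially on $x$.

\begin{definition}
Put $\cF=H\otimes\oo[x,u]$ and $A=\cF/u\cF$, the latter with the product $*$.
The operators
\[
 t_i=u\,\partial_{x_i}+\one_{e_i}*
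\]
commute, by flatness, and $[t_i,x_j]=u\delta_{ij}$. They make $\cF$ a graded
module over the Weyl algebra $\sD=\oo[u]\langle t,x\rangle$, with
$\deg t_i=m_i$. We call $\cF$ the \emph{quantum module}, and we write
$\cP=\cF/s\cF$.
\end{definition}

Each graded piece of $\cF$ is free of finite rank over $\oo$. An element of
$\sD$ acts on $A$ as multiplication by its value on $1$, so we also write
$t_i$ for $\one_{e_i}\in A$.

\begin{lemma}[Relations act by derivations]\label{lem:derivation}
Let $P\in\sD$ satisfy $P\cdot1=0$ in $\cF$. Then $P\cF\subset u\cF$, and
$u^{-1}P$ induces an $\oo$-linear derivation $\partial_P$ of $A$.
\end{lemma}
\begin{proof}
The first assertion holds because $P$ acts on $A$ as multiplication by zero.
For the second it suffices to show that $[\partial_P,a*]$ is a multiplication
operator when $a=x_i$ or $a\in H$. Evaluation at $1$ then gives the Leibniz
rule for these generators of $A$. For $a=x_i$, the commutator comes from
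$u^{-1}[P,x_i]\in\sD$.

Let $a\in H$ have pure parity, and let $\epsilon$ be a variable of the same
parity with $\epsilon^2=0$. Write $P$ as a noncommutative polynomial in $t$
and $x$. Replacing $\tau$ by $\tau+\epsilon a$ changes $t_i$ to
$t_i+\epsilon\dot t_i$ and $P$ to $P+\epsilon\dot P$. Flatness gives
$u\dot t_i=[t_i,a*]$, and hence $u\dot P=[P,a*]$. Modulo $u$, the operator
$P+\epsilon\dot P$ is multiplication, for the deformed product, by its value
on $1$. This value has the form $\epsilon c$. Thus
$[\partial_P,a*]=\dot P=c*$ on $A$.
\end{proof}

\begin{lemma}[The fundamental solution]\label{lem:solution}
There is an $\oo[u]$-linear map $\Phi:\cF\to\cP[u^{-1}][[s]]$ of degree zero
which is the identity modulo $s$ and commutes with all $t_i$ and $x_i$.
\end{lemma}
\begin{proof}
By the divisor axiom and flatness, $us\partial_s+\omega*$ commutes with the
$t_i$. Write $\omega*=\sum_d\Omega_ds^d$. Here $\Omega_0$ is the cup product
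with $\omega$, so $ud+\operatorname{ad}\Omega_0$ is invertible on
$\operatorname{End}(H)[x,u^{\pm1}]$ for $d\ge1$. Define
$\Phi=\sum_d\Phi_ds^d$ by
\[
 \Phi_0=1,\qquad
 (ud+\operatorname{ad}\Omega_0)\Phi_d=\sum_{e<d}\Phi_e\Omega_{d-e}.
\]
Then $\Phi$ conjugates $us\partial_s+\omega*$ to $us\partial_s+\Omega_0$.
The difference $\Phi t_i\Phi^{-1}-t_i|_{s=0}$ has the form
$\sum_{d\ge1}T_ds^d$ with $T_d\in\operatorname{End}(H)[x,u^{\pm1}]$, and it
commutes with $us\partial_s+\Omega_0$. Hence
$(ud+\operatorname{ad}\Omega_0)T_d=0$ and $T_d=0$.
\end{proof}

\section{The quantum module at \texorpdfstring{$s=0$}{s=0}}\label{sec:zero}

The goal of this section is to show that, after a change of generators of the
Weyl algebra, $\cP$ is built from the restriction and Gysin maps between
strata. For $i\in I$, let $\iota_{i*}:H^*(D_I)\to H^{*+2}(D_{I\setminus i})$
be the Gysin map.

\begin{lemma}\label{lem:degree-zero}
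Let $0\le v_j<\ell_j$ for all $j$, and let $\alpha\in H^*(D_{I(v)})$. In
$\cP$ one has
\[
 t_i(\alpha\one_v)=
 \begin{cases}
 \alpha|_{D_{I(v+e_i)}}\,\one_{v+e_i},&v_i<\ell_i-1,\\[2pt]
 \ell_i^{-1}\bigl((\iota_{i*}\alpha)\one_{v'}-x_i\,\alpha\one_{v'+e_i}\bigr),
   &v_i=\ell_i-1,
 \end{cases}
\]
where $v'=v-v_ie_i$.
\end{lemma}
\begin{proof}
Only constant maps contribute. For $a\in\N^r$ put $\bar a=\sum_ja_j$. The
coefficient of $x^a$ is computed on a stack finite over
$\overline M_{0,3+\bar a}\times D_I$, where $I=I(v+e_i+a)$. Its virtual class
is the Euler class of $\bigoplus_{j\in I}\mathbb E_j\otimes\cO(\mathcal D_j)$.
Here $\mathbb E_j$ is the first cohomology of a line bundle of degree zero on
the twisted curve, with the prescribed ages in the direction $j$, and its
Chern classes come from $\overline M_{0,3+\bar a}$. Its rank is the sum of
those ages minus one:
\[
 \operatorname{rank}\mathbb E_j
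  =\lceil(v_j+\delta_{ij}+a_j)/\ell_j\rceil-1 .
\]
This is zero if $a_j=0$. If $a_j\ge1$ it is less than $a_j$, except when
$j=i$, $a_i=1$, and $v_i=\ell_i-1$. The integral over
$\overline M_{0,3+\bar a}$ vanishes unless the ranks add up to at least
$\bar a$. Only two cases remain.

If $a=0$, there is no obstruction bundle. The product is a restriction when
$v_i<\ell_i-1$. Otherwise it is the pushforward along the divisor
$\mathcal D_i$, which is $\ell_i^{-1}\iota_{i*}$.

If $a=e_i$ and $v_i=\ell_i-1$, the coefficient is the degree of the line
bundle $\mathbb E_i$ on $\overline M_{0,4}$. The ages at the markings are
$\frac1{\ell_i},\frac1{\ell_i},1-\frac1{\ell_i},1-\frac1{\ell_i}$, and the
ages at the nodes of the three singular curves are $\frac2{\ell_i},0,0$.
With $b(y)=y(1-y)$, Chiodo's Riemann--Roch formula \cite{Chiodo} gives
$\deg\mathbb E_i=\frac12\bigl(b(2/\ell_i)-4b(1/\ell_i)\bigr)=-1/\ell_i$.
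\end{proof}

For one divisor this is the quantum differential equation of
$[\C/\mu_{\ell_i}]$; compare \cite{CCIT}. On $\cP$ define
\[
 W_0=\sum_it_i^{\ell_i},\qquad\lambda_i=x_i+\partial W_0/\partial t_i.
\]
The $\lambda_i$ commute, and $[t_i,\lambda_j]=u\delta_{ij}$. For $v\in\Z^r$
and $\alpha\in H^*(D_{I(v)})[u]$ put
\[
 [\alpha]_v=\prod_{v_i>0}t_i^{v_i-1}\prod_{v_i\le0}\lambda_i^{-v_i}\,
             (\alpha\one_{e_{I(v)}}).
\]

\begin{proposition}\label{prop:classical}
The maps $\alpha\mapsto[\alpha]_v$ give a decomposition
\[
 \cP=\bigoplus_{v\in\Z^r}\cP_v,\qquad\cP_v\cong H^*(D_{I(v)})[u],
\]
with $t_i\cP_v\subset\cP_{v+e_i}$ and $\lambda_i\cP_v\subset\cP_{v-e_i}$.
On $\cP_v$ the following hold.
\begin{enumerate}[(i)]
\item The map $t_i$ is bijective if $v_i>0$, and is restriction if $v_i=0$.
\item The map $\lambda_i$ is bijective if $v_i\le0$, and is $\iota_{i*}$ if
$v_i=1$.
\item The map $\lambda_it_i$ is multiplication by $[D_i]-v_iu$.
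\end{enumerate}
\end{proposition}
\begin{proof}
Lemma~\ref{lem:degree-zero} gives
\[
 t_i(\alpha\one_{e_I})=\alpha|_{D_{I\cup i}}\one_{e_{I\cup i}}\quad(i\notin I),
 \qquad
 \lambda_i(\alpha\one_{e_I})=(\iota_{i*}\alpha)\one_{e_{I\setminus i}}
 \quad(i\in I).
\]
Operators with different indices commute, so the same formulas hold for
$[\alpha]_v$ whenever $v_i=0$ or $v_i=1$, respectively. The projection and
self-intersection formulas give (iii) for these two values of $v_i$, and
$[t_i,\lambda_i]=u$ gives it for all others. It follows that the span of the
$[\alpha]_v$ is stable under $t_i$ and $\lambda_i$, hence under $x_i$. It
contains $H$, so it is all of $\cP$.

To see that the surjection $\bigoplus_vH^*(D_{I(v)})[u]\to\cP$ is injective,
compare Hilbert series. The space $H^*(D_I)[u]$ occurs on the two sides with
multiplicities
\[
 \prod_{i\in I}\frac{T^{m_i}}{1-T^{m_i}}
   \prod_{i\notin I}\frac1{1-T^{\ell-m_i}}
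 \qquad\text{and}\qquad
 \prod_{i\in I}\bigl(T^{m_i}+T^{2m_i}+\cdots+T^{\ell-m_i}\bigr)
   \prod_{i=1}^r\frac1{1-T^{\ell-m_i}}.
\]
These are equal. The bijectivity assertions now follow from the definition
of $[\alpha]_v$.
\end{proof}

For $\alpha\in H^j(D_{I(v)})$, give $u^a[\alpha]_v$ the \emph{level} $k$ and
the height $m$ defined by
\begin{equation}\label{eq:level}
 k=a+\tfrac12j+\sum_i\max(-v_i,0),\qquad m=|v|.
\end{equation}
Its degree is $\ell k+m$, and $m\ge-\ell k/3$ because $m_i\le\ell/3$. Since
the strata are connected, the part of level zero is $\C[t]\cdot1$, the
Stanley--Reisner ring. By \eqref{eq:cy} and
Proposition~\ref{prop:classical}(iii),
\begin{equation}\label{eq:euler}
 \sum_im_i\lambda_it_i\ \text{ acts on }\cP_v\text{ as }-|v|\,u.
\end{equation}

\section{The second grading}\label{sec:grading}

This section lifts the level and the height from $\cP$ to $\cF$ and proves
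Theorem~\ref{thm:conormal}(i).

Let $W\in\oo[t]$ be homogeneous of degree $\ell$, with $W\equiv W_0$ modulo
$s$. Put
\[
 \lambda_i=x_i+\frac{\partial W}{\partial t_i},\qquad
 \Theta=\sum_im_i\lambda_it_i=\sum_im_ix_it_i+\ell W,\qquad
 \Phi_W=e^{-(W-W_0)/u}\,\Phi .
\]
The exponential converges $s$-adically. The map $\Phi_W$ carries the
operators $t_i,\lambda_i$ on $\cF$ to the operators of the same names on
$\cP$. For every $d\ge1$ it therefore gives an isomorphism
\begin{equation}\label{eq:trivial}
 (\cF/s^d)[u^{-1}]\cong\cP[u^{-1}]\otimes\C[s]/(s^d)
\end{equation}
commuting with $t_i$, $\lambda_i$, and $\Theta$.

\begin{proposition}[Choice of the potential]\label{prop:potential}
One can choose $W$ so that $\Theta\cdot1=0$ in $\cF$.
\end{proposition}
\begin{proof}
By \eqref{eq:euler}, the equality holds modulo $s$. Suppose that
$\Theta\cdot1\equiv s^d\varepsilon$ modulo $s^{d+1}$, with $d\ge1$ and
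$\varepsilon\in\cP$. The element $\varepsilon$ has degree $\ell$ and involves
only even cohomology. Its components thus have integral level $k$, with
$\ell=\ell k+m\ge2\ell k/3$. Hence $(k,m)$ is $(0,\ell)$ or $(1,0)$.

Applying $\Phi_W$ shows that $\varepsilon$ is the coefficient of $s^d$ in
$\Theta\,\Phi_W(1)$. By \eqref{eq:euler} it has no component of height zero.
So $\varepsilon$ has level zero, and $\varepsilon=f(t)\cdot1$ for a
polynomial $f$ of degree $\ell$. Replacing $W$ by $W-s^df/\ell$ makes
$\Theta\cdot1$ vanish modulo $s^{d+1}$. The successive corrections converge.
\end{proof}

We fix such a $W$ from now on.

\begin{proposition}[The bigrading]\label{prop:bigrading}
There is a decomposition $\cF=\bigoplus_{k,m}\cF^k_m$ into finite free
$\oo$-modules which lifts \eqref{eq:level} and is preserved by
\eqref{eq:trivial}. The operators $t_i$, $\lambda_i$, $u$ have bidegrees
$(0,m_i)$, $(1,-m_i)$, $(1,0)$. Moreover:
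\begin{enumerate}[(i)]
\item The induced decomposition makes $A$ a bigraded ring.
\item The ring $R=A^0=\cF^0$ is generated over $\oo$ by the $t_i$, and $R/sR$
is the Stanley--Reisner ring. Each $A^k$ is a finite $R$-module.
\item For $m<\ell/2$, the classes $\one_v$ with $v\in B(\Z)$ and $|v|=m$ form
a basis of $R_m$. In this range the product is the small quantum product.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:derivation}, the operator $\theta=-u^{-1}\Theta$ acts on
$\cF$ and induces a derivation of $A$. It preserves degrees, and modulo $s$
it is the height operator. By Hensel's lemma, each graded piece of $\cF$ is a
direct sum of $\theta$-stable submodules indexed by integers $m$, on which
$\theta-m$ is divisible by $s$. On such a summand $(\theta-m)^d$ vanishes
modulo $s^d$. By \eqref{eq:trivial}, $\theta$ is diagonalizable on $\cF/s^d$.
Hence $\theta=m$ modulo $s^d$ for every $d$, and so $\theta=m$ on the summand.

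Let $\cF^k_m$ be the $m$-eigenspace in degree $\ell k+m$. The stated
bidegrees follow from the commutation relations, and (i) holds because
$\theta$ is a derivation. Levels are nonnegative, so $\cF^0=A^0$. By
Proposition~\ref{prop:classical}, the part of $\cP/u\cP$ of level $k$ is a
finite $\C[t]$-module, generated by $1$ if $k=0$. Nakayama's lemma in each
bidegree gives (ii). Finally, $x_i$, $u$, and all classes of positive
cohomological degree have degree at least $\ell/2$. This gives (iii).
\end{proof}

\part{Mirror symmetry for Hodge numbers}\label{part:two}

\section{The conormal bundle of an orbifold mirror}\label{sec:conormal}

This section proves Theorem~\ref{thm:conormal}(ii). Assume that $R_\K$ is
generated in degree one and that $Y_\ell=\Proj R_\K$ is smooth, and put
$L=\cO_{Y_\ell}(1)$. The punctured cone $U$ is a $\Gm$-torsor over $Y_\ell$,
so it is smooth. Let $\mathfrak a\subset\K[t]$ be the ideal of $R_\K$, let
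$\cN$ be the normal bundle of $U$ in $\A^r_\K$, and let
$\cA=\bigoplus_k\cA^k$ be the sheaf of $\cO_U$-algebras defined by $A_\K$.

\subsection{The generic ranks}

\begin{lemma}\label{lem:ranks}
The scheme $U$ has pure dimension $n+1$. Put $c=r-n-1$. At every generic
point of $U$, the rank of $\cA^k$ is at most $\dim\Sym^k\C^c$ for $k\in\N$,
and is zero for $k\notin\N$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hilbert}, the minimal primes $\mathfrak q_\sigma$ over $sR$
are indexed by the sets $\sigma$ for which $D_\sigma$ is a point. Their
intersection is $sR$. Let $\mathfrak p$ be a minimal prime of $R$, and write
$\mathfrak p=\Ann(g)$. Since $R$ is free over $\oo$, we may divide $g$ by a
power of $s$ and assume $g\notin sR$. Then $g\notin\mathfrak q_\sigma$ for
some $\sigma$, so $\mathfrak p\subset\mathfrak q_\sigma$. The graded ring
$R/\mathfrak p$ is flat over $\oo$, and its Hilbert function lies between
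those of $\C[t_i:i\in\sigma]$ and of $R$. This proves the first assertion.

Proposition~\ref{prop:classical} gives
\[
 (A/sA)[t_\sigma^{-1}]
   =\C[t_i^{\pm1}:i\in\sigma][\lambda_j:j\notin\sigma].
\]
By Nakayama's lemma, the localization of $A^k$ at $\mathfrak q_\sigma$ is
generated by the monomials of degree $k$ in these $c$ elements $\lambda_j$.
The same then holds at $\mathfrak p$.
\end{proof}

\subsection{The canonical homomorphism}
Let $\Lambda=\Spec_U\Sym\cN$ be the total space of the conormal bundle. It is
smooth of pure dimension $r$.

\begin{lemma}\label{lem:rho}
There is a surjective homomorphism of bigraded $\cO_U$-algebras
$\rho:\cA\to\Sym\cN$ sending $\lambda_i$ to the class of
$\partial/\partial t_i$. Its kernel $\cJ$ vanishes at the generic points of
$U$.
\end{lemma}
\begin{proof}
If $f\in\mathfrak a$, then $f\cdot1=0$ in $\cF_\K$, because $\cF^0=R$.
Lemma~\ref{lem:derivation} gives a derivation $\partial_f$ of $A_\K$, which
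lowers the level by one and hence is $R_\K$-linear. From the definition,
\[
 \partial_{gf}=g\,\partial_f\quad(g\in\K[t]),\qquad
 [\partial_f,\partial_{f'}]=0,\qquad
 \partial_f(\lambda_i)=\partial f/\partial t_i .
\]
In particular $\partial_f$ depends only on the class of $f$ in
$\mathfrak a/\mathfrak a^2$. Locally on $U$, choose a homogeneous basis
$f_1,\ldots,f_c$ of $\mathfrak a/\mathfrak a^2$. Let $y_1,\ldots,y_c$ be the
dual basis of $\cN$, with $y_j$ of bidegree $(1,-\deg f_j)$. Define
\[
 \rho(a)=\operatorname{pr}_0\exp\Bigl(\sum_jy_j\partial_{f_j}\Bigr)a,
\]
where $\operatorname{pr}_0:\cA\to\cA^0=\cO_U$ is applied to the coefficients.
This is a homomorphism independent of the basis, and
$\rho(\lambda_i)=\sum_jy_j\,\partial f_j/\partial t_i$. These elements
generate $\cN$, so $\rho$ is surjective. The last assertion follows from
Lemma~\ref{lem:ranks}.
\end{proof}

\subsection{Duality and the global isomorphism}
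The annihilator of $\cJ$ in $\cA$ is a module over $\cA/\cJ$, so we regard it
as a sheaf on $\Lambda$. Let $\Gm$ act through the degree $\ell k+m$. On $U$
this is the action defining the cone.

\begin{lemma}\label{lem:annihilator}
The sheaf $\Ann\cJ$ is $\Gm$-equivariantly isomorphic to the pullback to
$\Lambda$ of $K_U^{\otimes2}$.
\end{lemma}
\begin{proof}
\emph{Step 1: self-duality of $\cA$.}
Put $S=\K[x]$ and $A_c=H_c\otimes S$. The Poincar\'e pairing is an
isomorphism of $A_\K$-modules $A_c\to\Hom_S(A_\K,S)$ of degree $-\ell(n+1)$.
Let $\phi:A_c\to A_\K$ be the map forgetting supports. Since $D_i$ is
compact, $t_i=\phi(c_i)$ for a class $c_i\in H_c$. One has
$\phi(a*c_i)=t_i*a$ for $a\in A_\K$, and $\phi(b)*c_i=t_i*b$ for $b\in A_c$
by the symmetry of Gromov--Witten invariants. Thus $\phi$ becomes an
isomorphism when any $t_i$ is inverted.

\emph{Step 2: the canonical sheaf of $\Lambda$.}
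Let $\bar A$ be the image of $A_\K$ in $\Gamma(\Lambda,\cO_\Lambda)$. It is
finite over $S$, and $\Lambda$ is the open subset $t\ne0$ of $\Spec\bar A$.
By Step~1, $\Ann\cJ$ is the restriction to $\Lambda$ of $\Hom_S(\bar A,S)$.
Since $\dim\Lambda=r=\dim S$, duality for a finite morphism identifies the
restriction of $\Hom_S(\bar A,S)\,dx_1\cdots dx_r$ with $K_\Lambda$. We
obtain an isomorphism $\Ann\cJ\to K_\Lambda$ of degree
\[
 -\ell(n+1)+\sum_i(\ell-m_i)=\ell c-\sum_im_i .
\]

\emph{Step 3: comparison of weights.}
In the notation of Lemma~\ref{lem:rho}, the form
$\eta=dt_1\cdots dt_r/df_1\cdots df_c$ is a local generator of $K_U$. The
assignment $\eta^{\otimes2}\mapsto\eta\wedge dy_1\cdots dy_c$ is independent
of the basis, and it identifies the pullback of $K_U^{\otimes2}$ with
$K_\Lambda$. Its degree is
\[
 \Bigl(\ell c-\sum_j\deg f_j\Bigr)-\Bigl(\sum_im_i-\sum_j\deg f_j\Bigr)
  =\ell c-\sum_im_i .
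\]
The two degrees agree, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conormal}]
Part (i) is contained in Proposition~\ref{prop:bigrading}. For (ii) we show
that $\cJ=0$. The map $\rho:\Ann\cJ\to\cO_\Lambda$ is an isomorphism over the
generic points of $U$, by Lemma~\ref{lem:rho}. Restrict it to the zero
section. By Lemma~\ref{lem:annihilator} we obtain an invariant section of
$K_U^{\otimes-2}$, that is, a section of $K_{Y_\ell}^{\otimes-2}$, which is
nonzero on every component. The Hilbert polynomial of $Y_\ell$ is $h$, so
$K_{Y_\ell}\cdot L^{n-1}=0$ by Lemma~\ref{lem:hilbert}. The section therefore
has no zeros.

Thus near each point of $U$ the ideal $\Ann\cJ$ contains an element whose
component of level zero is invertible. This ideal is graded by level, so it
contains that component. Hence $\cJ=0$.
\end{proof}

\begin{corollary}\label{cor:tate}
Under the same hypotheses, $H^{p,q}(D_I)=0$ for $p\ne q$ and
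$I\ne\varnothing$. The same holds for the strata of the Kulikov degeneration,
and the limit mixed Hodge structure is Hodge--Tate.
\end{corollary}
\begin{proof}
Grade $H$ by $p-q$, using the Deligne splitting of its mixed Hodge structure.
The coefficients of $*$ are given by algebraic cycles, so they are morphisms
of mixed Hodge structures up to Tate twist. They therefore preserve this
grading, for which $t_i$, $x_i$, and $\lambda_i$ have degree zero. Let
$A'\subset A$ be the sum of the pieces with $p\ne q$. By
Theorem~\ref{thm:conormal}, $A_\K[t_i^{-1}]$ is generated by $t_i^{-1}$ and
the $t_j,\lambda_j$, so $A'_\K[t_i^{-1}]=0$. Since $A'$ is flat over $\oo$,
also $A'[t_i^{-1}]=0$. For $i\in I$, Proposition~\ref{prop:classical}(i)
shows that $H^*(D_I)\one_{e_I}$ injects into $(A/sA)[t_i^{-1}]$. This proves
the first assertion.

Every stratum of the Kulikov degeneration is dominated by a stratum of the
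model, and pullback on cohomology is injective. The last assertion follows
from Steenbrink's weight spectral sequence \cite[Chapter~11]{PS}.
\end{proof}

\section{The Koszul complex and the Hodge numbers}\label{sec:hodge}

The goal now is to read the Hodge numbers of $Y_\ell$ from the conormal
description.

\subsection{The complex and its special fiber}
Let $\mathcal G$ be $\cF$ or its quotient by some of $u$ and $s^d$. The
operators $\lambda_i$ extend to the localizations $\mathcal G[t_J^{-1}]$ by
the rule $[\lambda_i,g]=-u\,\partial g/\partial t_i$. Introduce exterior
variables $\xi_i$ of bidegree $(1,-m_i)$, and write $\xi_E$ for their product
over a subset $E\subset\{1,\ldots,r\}$.

\begin{definition}
The \emph{\v Cech--Koszul complex} $\mathsf C(\mathcal G)$ is the part of
height zero of
\[
 \bigoplus_{J\ne\varnothing}\ \bigoplus_E\ \mathcal G[t_J^{-1}]\,\xi_E .
\]
The indicated term has cohomological degree $\#J-1-\#E$. The differential is
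the sum of the \v Cech differential and the Koszul differential
$\xi_i\mapsto\lambda_i$. It preserves the level, and we write $H^i(-)^k$ for
the cohomology of level $k$.
\end{definition}

The terms of $\mathsf C(\cF)$ are flat over $\oo[u]$, and the other complexes
are its reductions. Let $\cX^*$ be the inverse image of a small punctured
disk around $0\in C$. Its cohomology has a mixed Hodge structure, independent
of the model.

\begin{lemma}\label{lem:special}
One has $H(\mathsf C(\cP))\cong H(\mathsf C(\cP/u))[u]$ and
\[
 H^i(\mathsf C(\cP/u))^k\cong\gr^W_{2k}H^{2k+i}(\cX^*).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: reduction to one multidegree.}
Give $\xi_i$ the multidegree $-e_i$. Both complexes split according to
multidegrees $w\in\Z^r$ with $|w|=0$. If $w\ne0$, there are indices with
$w_i>0$ and $w_j<0$. By Proposition~\ref{prop:classical}(i), inverting $t_i$
has no effect in multidegree $w$. The complex thus becomes acyclic when the
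terms with $J=\varnothing$ are added. Those terms themselves form an acyclic
complex, by Proposition~\ref{prop:classical}(ii) for $\lambda_j$. Hence only
$w=0$ contributes.

\emph{Step 2: multidegree zero.}
The term indexed by $(J,E)$ is $H^*(D_{J\cup E})[u]$, with $H^j$ in level
$\frac j2+\#E$. The \v Cech maps are restrictions. The Koszul map removing
$i\in E$ is $\iota_{i*}$ if $i\notin J$, and is multiplication by $[D_i]$ if
$i\in J$. None of these involves $u$, so the complex has the form $G[u]$.
This proves the first assertion.

\emph{Step 3: the weight spectral sequence.}
Let $\jmath$ be the inclusion of $\cX\setminus D$. The cohomology of $\cX^*$
is the hypercohomology of $\C_D\otimes R\jmath_*\C$. The Mayer--Vietoris
resolution of the first factor has terms $\C_{D_J}[1-\#J]$. The canonical
filtration of the second has graded pieces $\C_{D_E}(-\#E)[-\#E]$, joined by
Gysin maps. The product filtration gives a spectral sequence of mixed Hodge
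structures with first page $G$. The part of $G$ of degree $i$ and level $k$
is pure of weight $2k$ and contributes to $H^{2k+i}(\cX^*)$. The higher
differentials would change the weight, so they vanish.
\end{proof}

\subsection{Invariance under the quantum deformation}
The next result does not require smoothness.

\begin{proposition}\label{prop:free}
The $\oo$-module $H(\mathsf C(A))$ is free, and its reduction modulo $s$ is
$H(\mathsf C(\cP/u))$.
\end{proposition}
\begin{proof}
Put $b=\dim H(\mathsf C(\cP/u))$. In each level, $\mathsf C(A)$ computes the
hypercohomology of a bounded complex of coherent sheaves on $\Proj R$, by
Proposition~\ref{prop:bigrading}(ii). Its cohomology in that level is
therefore finitely generated over $\oo$. Suppose that $H(\mathsf C(A))$ has
$b_1$ free summands and $b_2$ cyclic torsion summands in total. The universal
coefficient theorem gives
\[
 b=b_1+2b_2,\qquad\dim H(\mathsf C(A/s^d))=db_1+O(1)\quad(d\to\infty).
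\]

By Lemma~\ref{lem:special} and the $s$-adic filtration,
$H(\mathsf C(\cF/s^d))$ is a finitely generated $\C[u]$-module. By
\eqref{eq:trivial}, its rank is $db$. Reduction modulo $u$ gives
$\dim H(\mathsf C(A/s^d))\ge db$. Hence $b_1\ge b$ and $b_2=0$.
\end{proof}

\subsection{Two Lefschetz operators}

\begin{theorem}[Hodge numbers of an orbifold mirror]\label{thm:orbifold}
Suppose that $R_\K$ is generated in degree one and $Y_\ell$ is smooth. Then
$h^{n-p,q}(Y_\ell)=h^{p,q}(X)$ for all $p,q$.
\end{theorem}
\begin{proof}
Write $Y=Y_\ell$.

\emph{Step 1: polyvector fields on the cone.}
Let $\cE$ be the bundle on $Y$ of invariant vector fields on $U$. It is the
Atiyah extension $0\to\cO_Y\to\cE\to T_Y\to0$ of $L$. Identify $\xi_i$ with
$\partial/\partial t_i$, and put $\mathcal T=T_{\A^r}|_U$. By
Theorem~\ref{thm:conormal}, the Koszul complex of $\cA$ in level $p$ is
\[
 \wedge^p\mathcal T\longrightarrow\wedge^{p-1}\mathcal T\otimes\cN
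  \longrightarrow\cdots\longrightarrow\Sym^p\cN,
\]
in degrees $-p,\ldots,0$. It resolves $\wedge^pT_U$.
Proposition~\ref{prop:free} and Lemma~\ref{lem:special} therefore give
\begin{equation}\label{eq:cone}
 c^{p,q}:=\dim H^q(Y,\wedge^p\cE)=\dim\gr^W_{2p}H^{p+q}(\cX^*).
\end{equation}

\emph{Step 2: monodromy.}
We use the standard properties of the limit mixed Hodge structure
\cite[Chapter~11]{PS}. The monodromy is unipotent, and its logarithm
$\mathsf N$ maps $\gr^W_wH^j_{\lim}$ onto $\gr^W_{w-2}H^j_{\lim}$ for
$w\le j+1$. The Wang sequence
\[
 H^{j-1}_{\lim}\xrightarrow{\mathsf N}H^{j-1}_{\lim}(-1)\longrightarrow
 H^j(\cX^*)\longrightarrow H^j_{\lim}\xrightarrow{\mathsf N}H^j_{\lim}(-1)
\]
is an exact sequence of mixed Hodge structures. By Corollary~\ref{cor:tate},
$\dim\gr^W_{2p}H^{p+q}_{\lim}=h^{p,q}(X)$. Hence
\begin{equation}\label{eq:xside}
 c^{p,q}=h^{p,q}(X)-h^{p-1,q+1}(X)\qquad(0\le p\le q).
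\end{equation}
For $p=0$ this gives $h^0(\cO_Y)=h^n(\cO_Y)=1$. Thus $Y$ is geometrically
connected and $K_Y$ is effective. Since $K_Y\cdot L^{n-1}=0$, it is trivial.

\emph{Step 3: the polarization.}
Triviality of $K_Y$ gives an exact sequence
\[
 0\longrightarrow\Omega_Y^{n-p+1}\longrightarrow\wedge^p\cE
  \longrightarrow\Omega_Y^{n-p}\longrightarrow0,
\]
whose connecting maps are, up to sign, cup product with $c_1(L)$. By hard
Lefschetz, the map out of $H^j(Y,\Omega_Y^{n-p})$ is surjective for
$j\ge p-1$. Hence
\begin{equation}\label{eq:yside}
 c^{p,q}=h^{n-p,q}(Y)-h^{n-p+1,q+1}(Y)\qquad(0\le p\le q).
\end{equation}
Induction on $p$ in \eqref{eq:xside} and \eqref{eq:yside} proves the theorem
for $p\le q$. For $p>q$, use
$h^{n-p,q}(Y)=h^{n-q,p}(Y)=h^{q,p}(X)=h^{p,q}(X)$.
\end{proof}

\section{Comparison with the Gross--Siebert family}\label{sec:gs}

This section proves Theorems~\ref{thm:approx} and~\ref{thm:main}. From now on
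$\cX$ is the Kulikov degeneration, with $r$ central components, and models
are written $b:\cX'\to\cX$. We call $(v,v',w,\beta')$ \emph{balanced} on
$\cX'$ if
\begin{equation}\label{eq:balance}
 D'_j\cdot\beta'=v_j+v'_j-w_j
 \quad\text{for every central component }D'_j,
\end{equation}
where $v,v',w\in B(\Z)$ are written in the coordinates of $\cX'$. Given
$v,v',w$ and $b_*\beta'$, there is at most one balanced numerical class
$\beta'$.

\subsection{The two sets of structure constants}
The algebra of \cite[Section~1]{GS} is
\[
 R^\GS=\bigoplus_{v\in B(\Z)}\C[[Q]]\,\vartheta_v,\qquad
 \vartheta_v\vartheta_{v'}=\sum_{w,\beta}N^\beta_{v,v',w}z^\beta\vartheta_w .
\]
Here $N^\beta_{v,v',w}$ is a genus-zero punctured invariant with contact
orders $v,v',-w$ and a point constraint. It vanishes unless the data are
balanced, so $R^\GS$ is graded by height. The product is commutative and
associative, and modulo the maximal ideal of $\C[[Q]]$ it is the
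Stanley--Reisner product. We use the following comparison.

\begin{theorem}[{Tseng--You \cite{TY}, Battistella--Nabijou--Ranganathan
\cite[Theorem~B]{BNR}, Johnston \cite[Theorem~1.1]{JohnstonRoot}}]
\label{thm:cited}
Let $v,v',w$ denote nonzero points of $B(\Z)$ with $|w|=|v|+|v'|$.
\begin{enumerate}[(i)]
\item On a fixed model, the coefficient of $z^{\beta'}\one_w$ in the small
quantum product $\one_v*\one_{v'}$ is independent of the root orders once
these are large and divisible. Its value $O^{\beta'}_{v,v',w}$ vanishes
unless the data are balanced.
\item Given finitely many quadruples $(v,v',w,\beta)$, there is a model on
which each of them satisfies
\[
 N^\beta_{v,v',w}=\sum_{b_*\beta'=\beta}O^{\beta'}_{v,v',w}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[The form of the cited statements]
The references work with projective pairs. To apply them, compactify $\cX$
over the completion of $C$ with normal-crossings fibers at infinity. Add
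these fibers and enough smooth fibers to the boundary, so that the log
canonical class is effective and supported at infinity. The curves counted in
the theorem lie in $D$, so the invariants do not change.

In \cite{TY} the root orders are pairwise coprime, which ours are not. In
genus zero this is immaterial. The stack of twisted curves carrying a root of
each $\cO(D_i)$ maps properly and birationally to the fiber product of the
stacks with one root each, and the obstruction theory is pulled back along
this map. This is the identity for $\eta$ in \cite[Theorem~B]{BNR}. Together
with the identities for $\alpha$ and $\omega$ there, it equates the
coefficient in (i) with a naive punctured invariant, in which no root order
appears.

Johnston states (ii) for one quadruple. The same ingredients give it for
finitely many. The sum over $\beta'$ of the logarithmic constants is the same
on every model \cite{JohnstonBir}, so we may first blow up until each $w$ is
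a multiple $ae_j$ of a ray generator. The refined class of \cite{BNR} is then
the virtual pullback of the divisor of a single monomial $\mu$. The point
constraint of \cite{GS} replaces this divisor by the divisor of $\mu^{1/a}$
on the normalized cyclic cover of degree $a$, whose pushforward is again the
divisor of $\mu$. So the logarithmic constant is the refined invariant with a
point insertion, on this model and on all its blowups. By
\cite[Theorem~B]{BNR}, the refined invariant equals the orbifold invariant on
every sufficiently refined blowup. One blowup therefore serves for all the
quadruples.
\end{remark}

\subsection{Curves contracted by the blowup}
The generators of the Stanley--Reisner ring of $\cX'$ have heights which grow
as the model is refined. Theorem~\ref{thm:cited}(ii) says nothing about
products in those heights. The next lemma supplies what we need there.

\begin{lemma}\label{lem:toric}
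Let $\cX'$ be any model, and let $v,v'\in B(\Z)$ be nonzero points in a
common cone of the dual complex of $\cX$. Then
$\sum_{b_*\beta'=0}O^{\beta'}_{v,v',w}$ is nonzero if and only if $w=v+v'$.
\end{lemma}
\begin{proof}
\emph{Step 1: reduction to a toric variety.}
Balancing against the divisors $b^*D_i$ shows that the sum vanishes unless
$w=v+v'$. Choose a maximal cone containing $v$ and $v'$, with corresponding
point $D_\sigma\in\cX$. The coefficient of $\one_w$ is an invariant with a
point constraint on the stratum of $w$, and we may choose this point over
$D_\sigma$. All curves counted then lie over $D_\sigma$, so the sum depends
only on an \'etale neighborhood of that point. We may thus replace
$(\cX,D,D_\sigma)$ by $\Pj^{n+1}$, its toric boundary, and a fixed point, and
replace $\cX'$ by the corresponding toric blowup $V$. A balanced class on $V$
has degree zero on the hyperplane at infinity, so it is contracted in
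$\Pj^{n+1}$.

On $V$, balancing forces $w=v+v'$ for arbitrary points $v,v'$ of the
cocharacter lattice, and it determines the curve class. The associative
algebra of \cite[Theorem~37]{TY}, with curve monomials set to $1$, therefore
has a product $\vartheta_v\vartheta_{v'}=c_{v,v'}\vartheta_{v+v'}$ with unit
$\vartheta_0$. It suffices to prove $c_{v,-v}\ne0$ for $v\ne0$. Indeed, every
$\vartheta_v$ is then invertible, so every $c_{v,v'}$ is nonzero.

\emph{Step 2: the curves counted by $c_{v,-v}$.}
Let $f$ be such a twisted stable map. Its markings $y_1,y_2,y_3$ have the
contact orders given by the lattice points $v,-v,0$, and $f(y_3)$ is the
identity of the torus. Let $\Gamma$ be the subcurve on one side of a node.
For each boundary divisor $V_j$, let $g_j$ be the total contact order along
$V_j$ of the markings on $\Gamma$, minus $V_j\cdot f_*[\Gamma]$. The age in
the direction $j$ on the other branch of the node is $g_j/\ell_j$ modulo
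$\Z$. The $g_j$ are bounded independently of the root orders. For large
orders, $g_j\ne0$ thus implies that the node maps to $V_j$. Hence $g$ is
supported on the rays of one cone, which are linearly independent. Its image
in the lattice is the sum of the lattice points of the markings on $\Gamma$.

If $\Gamma$ contains neither $y_1$ nor $y_2$, this gives $g=0$ and
$f_*[\Gamma]=0$, contradicting stability. So every node separates $y_1$ from
$y_2$. Suppose that the component containing $y_3$ has a node, and let
$\Gamma$ be the far side, say containing $y_1$. This component is not
contained in the boundary. Its intersection multiplicity with $V_j$ at the
node is bounded and congruent to $g_j$ modulo $\ell_j$, so $g_j\ge0$. Hence
$g$ is the contact vector of $v$, and again $f_*[\Gamma]=0$, a contradiction.

The source is therefore irreducible and meets the boundary only at $y_1,y_2$.
So $f$ is the lift of the closure of the cocharacter $v$. It is unobstructed,
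because vector fields of the torus generate the pulled-back tangent bundle at
the generic point. Thus $c_{v,-v}>0$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
\emph{Step 1: a one-parameter specialization.}
The base $\Spec\C[[Q]]$ is integral. The family is smooth over a nonempty
open subset, on which the Hodge numbers are constant
\cite[Th\'eor\`eme~5.5]{Deligne}. Choose a nonzero $g\in\C[[Q]]$ vanishing on
its complement. Choose an integral class $\omega$, positive on $Q\setminus0$,
for which $g$ has a unique term of least degree. This class is relatively
ample. The substitution $z^\beta=s^{\omega\cdot\beta}$ does not annihilate
$g$, so we may assume that $Y$ is the resulting fiber over $\C(\!(s)\!)$.

Work over the field of Puiseux series in $s$. Let $\mathsf V_d$ be the vector
space with basis the $\vartheta_v$ of height $d$; the points of height one
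are $e_1,\ldots,e_r$. A graded multiplication $\mu$ on
$\bigoplus_d\mathsf V_d$ gives linear maps
\[
 M_d(\mu):\Sym^d\mathsf V_1\longrightarrow\mathsf V_d,
\]
by multiplying the factors of each monomial in a fixed order. Their entries
are polynomials in the structure constants of height at most $d$. Let
$\mu_\GS$ be the specialized Gross--Siebert multiplication. Every
$M_d(\mu_\GS)$ is surjective, as one sees modulo $s$.

\emph{Step 2: a polynomial condition.}
By Gotzmann's theorem \cite{Gotzmann}, there is $d_0\ge1$ such that the
Hilbert scheme of subschemes of $\Pj^{r-1}$ with Hilbert polynomial $h$ is
closed in the Grassmannian of quotients of $\Sym^{d_0}\C^r$ of dimension
$h(d_0)$. Consider a graded quotient of the polynomial ring whose Hilbert
function is $h(d)$ for $d\ge1$. Its Hilbert point is its piece of degree
$d_0$, since its ideal and the saturation have the same codimension in that
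degree. The smooth subschemes with the Hodge numbers of $Y$ form an open
subset of the Hilbert scheme. There is consequently a complex polynomial $F$
in matrix entries with two properties: $F(M_{d_0}(\mu_\GS))\ne0$, and every
such quotient with $F(M_{d_0})\ne0$ defines a smooth scheme with the Hodge
numbers of $Y$.

\emph{Step 3: choice of the model.}
Let $e$ be the order in $s$ of $F(M_{d_0}(\mu_\GS))$. Apply
Theorem~\ref{thm:cited}(ii) to the finitely many quadruples with
$|w|\le d_0$, $\beta\in Q$, and $\omega\cdot\beta\le e$. On the resulting
model define $\mu'$ by the structure constants
\[
 \sum_{\beta'}O^{\beta'}_{v,v',w}\,s^{b^*\omega\cdot\beta'}\in\C[[s]].
\]
Then $M_{d_0}(\mu')\equiv M_{d_0}(\mu_\GS)$ modulo $s^{e+1}$, so
$F(M_{d_0}(\mu'))\ne0$. By Lemma~\ref{lem:toric}, the monomial with exponent
$v\in B(\Z)$ is sent modulo $s$ to a nonzero multiple of $\vartheta_v$. Hence
$M_d(\mu')$ is surjective for every $d$.

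\emph{Step 4: choice of the roots.}
Choose rational numbers $\epsilon_j$ such that
$\omega'=b^*\omega+\sum_j\epsilon_jD'_j$ is relatively ample on $\cX'$. After
replacing $s$ by a root, Part~\ref{part:one} applies to $\cX'$, $\omega'$,
and any sufficiently divisible $\ell$. By
Proposition~\ref{prop:bigrading}(iii), the resulting ring $R_\K$ has the basis
\[
 \vartheta_v=s^{-\sum_j\epsilon_jv_j}\,\one_v
\]
in heights less than $\ell/2$. Let $\mu_\ell$ be its multiplication in this
basis. Only finitely many effective classes have bounded $\omega'$-degree.
By Theorem~\ref{thm:cited}(i) and \eqref{eq:balance}, each structure constant
of $\mu_\ell$ therefore converges $s$-adically to that of $\mu'$ as $\ell$
becomes large and divisible.

Let $m'$ be the largest multiplicity in the central fiber of $\cX'$. For
suitable $\ell$, the maps $M_d(\mu_\ell)$ are surjective for $d\le m'$, and
$F(M_{d_0}(\mu_\ell))\ne0$. The ring $R$ is generated in heights at most
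$m'$, so $R_\K$ is generated in degree one. Its Hilbert function is $h$ in
positive degrees. By Step~2, $Y_\ell$ is smooth and has the Hodge numbers of
$Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $Y_\ell$ as in Theorem~\ref{thm:approx}. Corollary~\ref{cor:tate}
gives (ii), and Theorem~\ref{thm:orbifold} gives the Hodge numbers in (i). In
particular $h^{0,0}(Y)=h^{n,0}(Y)=1$. Thus $Y$ is connected and $K_Y$ is
effective. The Hilbert polynomial of $Y$ is $h$, so $Y$ has dimension $n$ and
$K_Y$ is trivial by Lemma~\ref{lem:hilbert}.
\end{proof}

\part{Examples}\label{part:three}

\section{Hypersurfaces degenerating to coordinate hyperplanes}
Let $n\in\{2,3\}$, and let $f$ be a general form of degree $n+2$ on
$\Pj^{n+1}$. Consider the pencil $y_0\cdots y_{n+1}=\pi f$ near $\pi=0$.
Blowing up the components of its central fiber one after another gives a
small resolution, which is a maximal Kulikov degeneration. Its dual complex
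is the boundary of a simplex, so the mirror is a hypersurface of degree $n+2$
in $\Pj^{n+1}$.

\begin{example}[Quartic surfaces]
For $n=2$, the components are four planes blown up in a total of $24$ points,
so $\sum_ib_2(D_i)=28$. By \eqref{eq:level}, for $m\ge1$ the rank of $A^1_m$
is
\[
 28+6(m-1)+4\binom{m+3}{2}=2(m+4)^2+2 .
\]
The three terms come from the components, the double curves, and the vectors
with one entry equal to $-1$. The right side is $h^0(Y,\cO_Y(m+4))$ for a
quartic surface $Y$, whose normal bundle is $\cO_Y(4)$. This agrees with
Theorem~\ref{thm:conormal}.
\end{example}

\begin{example}[Quintic threefolds]\label{ex:quintic}
For $n=3$, one component is the blowup of $\Pj^3$ along a smooth plane
quintic, and it has $h^{2,1}=6$. By Theorem~\ref{thm:main}(ii), every fiber
of the intrinsic mirror family is singular. This is consistent with the
classical singular model of the mirror quintic,
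$t_0\cdots t_4=z(t_0+\cdots+t_4)^5$, which has the expected Hodge numbers
only after a crepant resolution.
\end{example}

\end{document}
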